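\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kx}{\overline{K\cdot x}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ord}{ord}

\title[$GL(m)$-orbits on $\fgl(n)$]{The $GL(m)$-orbits on $\fgl(n)$: classification, closure order and normality}
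\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $GL(m,\C)$ act on $\fgl(n,\C)$ by conjugation through the upper left corner. For all $m\le n$ we classify the orbits, describe their closures by explicit rank inequalities, and prove that every orbit closure is normal and Cohen--Macaulay. For $m=n$ these are the theorems of Jordan, Gerstenhaber and Kraft--Procesi. For $m<n$ even the nilpotent orbits have moduli, and we show that an orbit closure can fail to have rational singularities. Taking $m=n-1$, we obtain standard forms for all matrices with any number of eigenvalue coincidences. The proof combines a dimension estimate from symplectic geometry with a vanishing theorem from geometric invariant theory.
\end{abstract}

\maketitle

\section{Introduction}

Fix $m\le n$, and let $K=GL(m,\C)$, placed in the upper left corner of $GL(n,\C)$, act on $\fg=\fgl(n,\C)$ by conjugation. When $m=n$, this action is described by three classical theorems. The orbits are classified by Jordan forms, their closures are given by rank inequalities \cite{Ge}, and these closures are normal and Cohen--Macaulay \cite{KP}. In this paper, we prove the corresponding three theorems for every $m$. The new difficulty is that a fibre of $\fg\to\fg/\!/K$ may contain infinitely many orbits, already for $m=2$ and $n=3$.

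To state the results, put $r=n-m$ and $R=\C[t]$. Write $x\in\fg$ as $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $A$ of size $m\times m$, and let $\chi_A=\det(t-A)$. For $z\in R^m$ and $u,y\in R^r$, set
\begin{equation}\label{eq:Psi}
\Psi_x(z,u,y)=\bigl((A-t)z+Bu,\ Cz+Du-y\bigr)\in R^n .
\end{equation}
For a nonzero $f\in R$ and a submodule $\Lambda\subset R^{2r}$, define
\begin{align*}
\Lambda_f(x)&=\{(u,y):\ \Psi_x(z,u,y)\equiv0 \bmod f\ \text{ for some } z\in R^m\},\\
c_f(x,\Lambda)&=\dim_{\C}\ R^n/\bigl(fR^n+\Psi_x(R^m\oplus\Lambda)\bigr).
\end{align*}
If $f$ is prime to $\chi_A$, then $\Lambda_f(x)$ is the graph modulo $f$ of the rational matrix $F_x=D+C(t-A)^{-1}B$. For other $f$ it carries information that polynomial invariants do not see. The integer $c_f(x,\Lambda)$ is the corank of a finite matrix whose entries are affine linear in $x$.

\begin{thm}\label{thm:A}
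Let $x,x'\in\fg$ have corners $A,A'$.
\begin{enumerate}
\item $x'\in K\cdot x$ if and only if $A'$ is similar to $A$ and $\Lambda_f(x')=\Lambda_f(x)$ for all $f$.
\item $x'\in\Kx$ if and only if, for all $f$,
\begin{equation}\label{eq:ineq}
c_f(x',\Lambda_f(x))\ \ge\ c_f(x,\Lambda_f(x)).
\end{equation}
\end{enumerate}
In both statements it is enough to test the divisors $f=(t-a)^k$ of $t\chi_A^2$.
\end{thm}

\begin{thm}\label{thm:B}
\begin{enumerate}
\item For every $x\in\fg$, the variety $\Kx$ is normal and Cohen--Macaulay.
\item For suitable $m<n$, there is a Gorenstein orbit closure which does not have rational singularities.
\end{enumerate}
\end{thm}

Theorem \ref{thm:data} completes the classification. It determines which invariants occur, constructs a representative from them, and gives the dimension of each orbit.

The proofs have three steps. We first reduce to a nilpotent operator together with a tuple of vectors. We then construct a proper birational morphism $Z\to\Kx$. The variety $Z$ is usually singular, but a dimension estimate for conormal varieties shows that it is a normal local complete intersection. Finally, we present $Z$ as the quotient of the stable locus of an affine scheme of quiver representations, and we show that the unstable locus contributes nothing to invariant cohomology. This last step gives normality, the Cohen--Macaulay property and the closure order together.

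For $m=n-1$, Colarusso and Evens \cite{CE} found the irreducible components of the variety $\fg(l)$ of matrices $x$ which have exactly $l$ eigenvalues in common with $A$. They announced as a further goal a standard form for all elements of $\fg(l)$. Our results give one, in terms of explicit sets $\cW(l)$ of chains of lattices in $\C[[\tau]]^2$ decorated by partitions (Definition \ref{dfn:walk}).

\begin{cor}\label{cor:C}
Let $m=n-1$. Fix the characteristic polynomials of $x$ and of $A$, and let $\prod_a(t-a)^{l_a}$ be their greatest common divisor. The $K$-orbits with these characteristic polynomials are in bijection with $\prod_a\cW(l_a)$. This parameter space has dimension $\sum_a\lfloor l_a/2\rfloor$. In particular, there are finitely many such orbits if and only if $l_a\le1$ for all $a$.
\end{cor}

We now describe earlier work. Nishiyama and Ohta \cite{NO} studied $GL(V)$ acting on an operator together with several vectors and covectors. They described the regular semisimple orbits, the components of the null cone and the generic orbits in those components, and they posed the problem of determining all orbits. Our theorems hold for any numbers of vectors and covectors, and they solve that problem for this action. In control theory $x$ is a linear system, and Theorem \ref{thm:A}(1) extends to all systems Kalman's theorem \cite{Ka} that a minimal system is determined by $F_x$. For one vector and no covectors there are finitely many nilpotent orbits. They are classified in \cite{AH,Tr}, their closure order is found in \cite{AH}, and the normality of their closures is Conjecture 1.1 of \cite{AHJ}, which is a special case of our result. For quiver representations in general, orbit closures need be neither normal nor Cohen--Macaulay \cite{Zw}.

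Several ideas used here are due to others. Encoding a linear system by a $\C[t]$-module is standard in control theory; see \cite{Fu}. The use of heights to classify elements and submodules comes from the proof of Ulm's theorem and from the theory of valuated groups \cite{KM,HRW}. Our quiver scheme is modelled on those of \cite{KP} and \cite{AHJ}, although, unlike those papers, we do not need the scheme itself to be normal. The vanishing argument is the method of Teleman's quantization theorem \cite{Te}; see also \cite{HL}.

\section{Preliminaries}

This section reduces the main theorems to a statement about nilpotent operators, and records the facts about preprojective algebras that we need.

\subsection{The module attached to a matrix}

It is convenient to allow rectangular matrices. Let $X_{m,r,s}$ be the space of matrices $x=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ of size $(m+s)\times(m+r)$, on which $g\in K$ acts by
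$$(A,B,C,D)\mapsto(gAg^{-1},gB,Cg^{-1},D).$$
The definitions of the introduction make sense with $u\in R^r$, $y\in R^s$, and $R^{m+s}$ in place of $R^n$. We prove Theorems \ref{thm:A} and \ref{thm:B}(1) in this generality.

Let $E(x)=R^{m+s}/\Psi_x(R^m\oplus0)$, and let $\eps_x:R^{r+s}\to E(x)$ send $(u,y)$ to the class of $\Psi_x(0,u,y)$. Division by $t-A$ gives
\begin{equation}\label{eq:E}
E(x)=\C^m\oplus R^s,\qquad t\cdot(z,y)=(Az,\,Cz+ty),
\end{equation}
and $\eps_x(u,y)=(Bu,Du-y)$ when $u$ is constant. By definition,
$$\Lambda_f(x)=\eps_x^{-1}(fE(x)),\qquad c_f(x,\Lambda)=\dim E(x)/(fE(x)+\eps_x(\Lambda)).$$
Both are $K$-invariant. Since $c_f(\cdot,\Lambda)$ is upper semicontinuous, every $x'\in\Kx$ satisfies \eqref{eq:ineq} for all $f$.

For $\Lambda\supset\Lambda_f(x)$ we have
$$c_f(x',\Lambda)\ge c_f(x',\Lambda_f(x))-\dim\Lambda/\Lambda_f(x),$$
with equality when $x'=x$. Thus \eqref{eq:ineq} implies
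\begin{equation}\label{eq:larger}
c_f(x',\Lambda)\ge c_f(x,\Lambda)\quad\text{for all }\Lambda\supset\Lambda_f(x).
\end{equation}
The case of equality, applied to $\Lambda=\Lambda_f(x)+(0\oplus R^s)$, reads
\begin{equation}\label{eq:corner}
c_f(x,\Lambda_f(x))=\dim\ker f(A)+\dim\frac{\Lambda_f(x)+(0\oplus R^s)}{\Lambda_f(x)} .
\end{equation}

\subsection{Reduction to nilpotent operators}

The following special case is proved in Section \ref{sec:Z}.

\begin{thm}\label{thm:nil}
Let $x=(A,B)\in X_{m,r,0}$ with $A^p=0$, $p\ge1$. Then $\Kx$ is normal and Cohen--Macaulay, and it contains every $x'$ which satisfies \eqref{eq:ineq} for $f=t,\dots,t^p$.
\end{thm}

We first explain why it gives the general case.

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}(1)]
\emph{Step 1: $s=0$.} Suppose that \eqref{eq:ineq} holds for the prime powers dividing the minimal polynomial of $A$. Then each generalized eigenspace of $A'$ has dimension at least that of the corresponding one of $A$, so $\chi_{A'}=\chi_A$. On the variety of pairs with this characteristic polynomial, the spectral projectors are fixed polynomials in the operator. They define an equivariant morphism to $K/L$, where $L$ is the product of the general linear groups of the generalized eigenspaces of $A$. Hence $\Kx\cong K\times_L\overline{L\cdot x}$, and $\overline{L\cdot x}$ is a product of orbit closures, one for each eigenvalue $a$. The inequality for $f=(t-a)^k$ involves only the generalized $a$-eigenspaces. Applying Theorem \ref{thm:nil} to $A-a$ on each factor, we see that $\Kx$ is normal and Cohen--Macaulay and contains $x'$.

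\emph{Step 2: $s>0$.} Put $\psi=t\chi_A$, $P=(R/\psi)^s$ and $\widetilde V=\C^m\oplus P$. We represent elements of $R/\psi$ by polynomials of degree at most $m$. Consider quadruples $x'=(A',B',C',D')$ in which $C'$ and $D'$ are allowed to have entries in $R/\psi$. Each defines an operator on $\widetilde V$ and a map $\C^{r+s}\to\widetilde V$, namely
$$(z,y)\mapsto(A'z,\,C'z+ty),\qquad (u,y)\mapsto(B'u,\,D'u-y).$$
Call this pair $\tilde x'$, and let $\Omega_0\subset X_{\dim\widetilde V,\,r+s,\,0}$ be the set of all such pairs. Let $\Omega$ be the set of pairs for which the module map $R^s\to\widetilde V$ given by the last $s$ vectors has kernel $\psi R^s$. Recording the resulting injection $P\to\widetilde V$ gives
$$\Omega=GL(\widetilde V)\times_H\Omega_0,\qquad H=K\ltimes\Hom_{\C}(\C^m,P).$$
If $\widetilde Y$ is the closure of $GL(\widetilde V)\cdot\tilde x$, then $\widetilde Y\cap\Omega$ is open in $\widetilde Y$, because on $\widetilde Y$ the kernel in question always contains $\psi R^s$.

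An element $\phi\in\Hom_\C(\C^m,P)$ acts on $\Omega_0$ by
$$C'\mapsto C'-\phi\,(t-A'),\qquad D'\mapsto D'+\phi B'.$$
Let $\Phi$ be the subgroup of those $\phi$ of degree less than $m$, and let $\Omega_1\subset\Omega_0$ be the locus where $C'$ is constant. By division with remainder, the action map $\Phi\times\Omega_1\to\Omega_0$ is an isomorphism. Next, $\phi(t-A)$ is constant modulo $\psi$ exactly when $\phi(t-A)=c'+\psi c$ with constant matrices $c,c'$. Substituting $A$ for $t$ on the right gives $c'=0$, so this happens exactly when $\phi=t\,c\adj(t-A)$. Applying the same computation to the $K$-conjugates of $x$, we get
$$H\cdot\tilde x\cap\Omega_1=K\cdot x+\mathcal L,\qquad \mathcal L=\{t\,c\adj(t-A)B:\ c\in\Hom(\C^m,\C^s)\},$$
where the vector space $\mathcal L$ is added to the block $D$. The elements of $\mathcal L$ have zero constant term. Therefore
$$\widetilde Y\cap\Omega\cong GL(\widetilde V)\times_H\bigl(\Phi\times\Kx\times\mathcal L\bigr),$$
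and $x'\in X_{m,r,s}$ lies in $\Kx$ if and only if $\tilde x'\in\widetilde Y$. By Step 1, $\widetilde Y$ is normal and Cohen--Macaulay. Hence so is $\Kx$.

For $x'\in X_{m,r,s}$ we have $E(\tilde x')=E(x')/\eps_{x'}(0\oplus\psi R^s)$. So $\Lambda:=\Lambda_f(\tilde x)$ equals $\Lambda_f(x)+(0\oplus\psi R^s)$, and $c_f(\tilde x',\Lambda)=c_f(x',\Lambda)$. By \eqref{eq:larger}, the inequality \eqref{eq:ineq} for $x,x'$ implies the one for $\tilde x,\tilde x'$. The operator of $\tilde x$ is annihilated by $t\chi_A^2$, so Step 1 gives Theorem \ref{thm:A}(2).

\emph{Step 3.} The conditions in Theorem \ref{thm:A}(1) are clearly necessary. If they hold for the prime powers dividing $t\chi_A^2$, then by \eqref{eq:corner} and part (2) each of $x,x'$ lies in the orbit closure of the other. So they are conjugate.
\end{proof}

\subsection{Modules over the preprojective algebra}

By a \emph{$\Pi$-module} we mean a sequence $N=(N_k)_{k\ge0}$ of finite dimensional vector spaces with maps $\alpha:N_k\to N_{k+1}$ and $\beta:N_{k+1}\to N_k$ such that $\alpha\beta=\beta\alpha$ on $N_k$ for all $k\ge1$. We write $\hom(N,N')$ for the dimension of the space of morphisms. We call $N$ \emph{small} if $N_0=0$ and $N_k=0$ for large $k$. For dimension vectors $e,e'$ of small modules, put
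$$(e,e')=\sum_{k\ge0}(e_{k+1}-e_k)(e'_{k+1}-e'_k)=\sum_{k\ge1}e'_k(2e_k-e_{k-1}-e_{k+1}).$$
If $e\ne0$, then $(e,e)$ is a positive even integer. It equals $2$ only when $e$ is the characteristic function of an interval. We put $GL(e)=\prod_kGL(e_k,\C)$, and we write $S_k$ for the one-dimensional module concentrated in degree $k$.

Let $T$ be a nilpotent operator on a finite dimensional space $Q$. A \emph{$T$-filtration} is a chain $Q=Q_0\supset Q_1\supset\cdots$, eventually zero, with $TQ_k\subset Q_{k+1}$. It is a $\Pi$-module $Q_\bullet$ with $\alpha=T$ and $\beta$ the inclusion. The quotients $Q/Q_k$ form a $\Pi$-module $Q/Q_\bullet$ in the same way. We set
\begin{equation}\label{eq:sigma}
q_k=\dim Q_k/Q_{k+1},\qquad \sigma_k=\dim\ker\bigl(T:Q_{k-1}/Q_k\to Q_k/Q_{k+1}\bigr).
\end{equation}

\begin{lem}\label{lem:pi}
Let $N$ be a small $\Pi$-module with dimension vector $e$.
\begin{enumerate}
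\item The variety of $\Pi$-module structures on $(\C^{e_k})_k$ has dimension $\dim GL(e)-\frac12(e,e)$.
\item $\hom(N,Q/Q_\bullet)\le\sum e_k\sigma_k$ and $\hom(Q_\bullet,N)\le\sum e_k(\sigma_k+q_k-q_{k-1})$.
\item The submodules of $Q/Q_\bullet$ with dimension vector $e$ form a variety of dimension at most $\sum e_k\sigma_k-\frac12(e,e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is due to Lusztig \cite{Lu}. The maps $\beta$ range over the representation space of a quiver of type $A$, which has dimension $\sum e_ke_{k+1}$ and finitely many $GL(e)$-orbits. The relations say that $\alpha$ is conormal to the orbit of $\beta$. So the variety is a finite union of conormal bundles, each of dimension $\sum e_ke_{k+1}=\dim GL(e)-\frac12(e,e)$.

For (2), take a nonzero vector $v\in N$ of lowest degree. All the vectors $\alpha^jv$ are killed by $\beta$, so the last nonzero one spans a submodule. Hence $N$ has a composition series with factors $S_k$. Both bounds are equalities for $N=S_k$, and they follow in general from left exactness.

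For (3), the pairs consisting of a module structure and an injective morphism to $Q/Q_\bullet$ form a principal $GL(e)$-bundle over the variety of submodules. Now use (1) and (2).
\end{proof}

\section{The varieties $Z$}\label{sec:Z}

Here we prove Theorems \ref{thm:nil} and \ref{thm:B}(2). Let $x=(A,B)$ with $A^p=0$, and put $V=\C^m=E(x)$. We use the notation
$$V_k=A^kV,\qquad v_k=\dim V_k,\qquad d_k=v_k-v_{k+1},\qquad \mu_k=d_{k-1}-d_k .$$
Thus $\mu_k$ is the number of Jordan blocks of size $k$. Let $Q=\eps_x(R^r)\subset V$, let $T=A|_Q$, and let $Q_k=Q\cap V_k=\eps_x(\Lambda_{t^k}(x))$. Define $q_k$ and $\sigma_k$ by \eqref{eq:sigma}. Since $Q_k/Q_{k+1}$ embeds in $V_k/V_{k+1}$, we have
\begin{equation}\label{eq:dom}
q_{k-1}-q_k\le\sigma_k\le\mu_k\qquad(k\ge1).
\end{equation}

Let $\iota:Q\to V$ be the inclusion, and let $Y$ be the closure of the $K$-orbit of $(A,\iota)$ in $\End(V)\times\Hom(Q,V)$. Every $(A',h)\in Y$ satisfies $A'h=hT$, and so $hT^jB=A'^j(hB)$ for all $j$. Thus $h$ is a polynomial function of $(A',hB)$, and the map $(A',h)\mapsto(A',hB)$ identifies $Y$ with $\Kx$.

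For filtered vector spaces, let $\Hom^i$ denote the linear maps which send the $k$-th step into the $(k+i)$-th step for all $k$. Consider the scheme
$$Z_0=\{(A',h)\in\Hom^1(V,V)\times\Hom^0(Q,V):\ A'h-hT=0\}.$$
Its equation takes values in $\Hom^1(Q,V)$, so each of its components has dimension at least
$$\delta:=\dim\Hom^1(V,V)+\sum_kq_kd_k .$$
Let $P_V\subset K$ be the stabilizer of the flag $V_\bullet$, and put $Z=K\times_{P_V}Z_0$. Forgetting the flag gives a proper morphism $\pi:Z\to\End(V)\times\Hom(Q,V)$.

\subsection{Normality of $Z$}

For $z=(A',h)\in Z_0$, put $Q'_k=h^{-1}(V_k)$ for $k\le p$, and $Q'_k=T^{k-p}Q'_p$ for $k>p$. This is a $T$-filtration containing $Q_\bullet$. Hence
$$N(z):=Q'_\bullet/Q_\bullet$$
is a small submodule of $Q/Q_\bullet$. We write $V_\bullet^{A'}$ for the flag $V_\bullet$ viewed as a $\Pi$-module with $\alpha=A'$. Then $h$ is a morphism $Q'_\bullet\to V_\bullet^{A'}$.

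\begin{lem}\label{lem:tangent}
$\dim T_zZ_0=\delta+\hom(V_\bullet^{A'},N(z))$.
\end{lem}

\begin{proof}
The trace pairing identifies the dual of $\Hom^1(Q,V)$ with the quotient $\Hom(V,Q)/\Hom^0(V,Q)$. The differential of the equation is $(\dot A,\dot h)\mapsto\dot Ah+A'\dot h-\dot hT$. A map $\xi:V\to Q$ annihilates its image if and only if
$$h\xi\in\Hom^0(V,V)\quad\text{and}\quad\xi A'-T\xi\in\Hom^1(V,Q).$$
The first condition says that $\xi(V_k)\subset Q'_k$. The second says that the induced maps $V_k\to Q'_k/Q_k$, which always commute with $\beta$, also commute with $\alpha$. These maps vanish exactly when $\xi\in\Hom^0(V,Q)$. By splitting the flag $V_\bullet$, we see that every morphism $V_\bullet^{A'}\to N(z)$ comes from some $\xi$. So the cokernel of the differential has dimension $\hom(V_\bullet^{A'},N(z))$.
\end{proof}

\begin{prop}\label{prop:normal}
The scheme $Z_0$ is an irreducible normal complete intersection of dimension $\delta$.
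\end{prop}

\begin{proof}
\emph{Step 1: irreducibility.} Fix a submodule $N=Q'_\bullet/Q_\bullet$ which occurs as some $N(z)$, and let $e$ be its dimension vector. The filtered space $\bar Q=Q/Q'_p$ has graded pieces of dimension $q'_k=q_k+e_k-e_{k+1}$ for $k<p$. On the locus $Z_N=\{z:N(z)=N\}$, the map $h$ ranges over the open subset of $\Hom^0(\bar Q,V)$ on which the associated graded map is injective. Given such an $h$, choose subspaces $U_k$ with
$$V_k=h(Q'_k)\oplus U_k\oplus\dots\oplus U_{p-1},\qquad u_k:=\dim U_k=d_k-q'_k .$$
Then $A'$ is prescribed on $h(Q)$, and on $U_k$ it is an arbitrary map to $V_{k+1}$. So $A'$ ranges over an affine space $\cA_h$ of dimension $\dim\Hom^1(V,V)-\dim\Hom^1(\bar Q,V)$. Therefore $Z_N$ is irreducible, and
\begin{equation}\label{eq:ZN}
\dim Z_N=\dim\Hom^1(V,V)+\sum_{k<p}q'_kd_k=\delta-\sum_ke_k\mu_k .
\end{equation}
Only finitely many vectors $e$ occur. By Lemma \ref{lem:pi}(3) and \eqref{eq:dom}, the locus where $N(z)$ has dimension vector $e$ has dimension at most
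\begin{equation}\label{eq:strata}
\delta-\sum_ke_k(\mu_k-\sigma_k)-\tfrac12(e,e)\ \le\ \delta-\tfrac12(e,e).
\end{equation}
So the locus $e=0$ is dense, and $Z_0$ is an irreducible complete intersection of dimension $\delta$. This locus is smooth by Lemma \ref{lem:tangent}.

\emph{Step 2: the possible singular divisors.} By Serre's criterion, it remains to show that the singular locus has codimension at least $2$. By \eqref{eq:strata}, we need only treat the case where $e$ is the characteristic function of an interval. A module structure is then a pair of scalars $(\alpha,\beta)$ with product zero on each edge of the interval. The structures in which both scalars vanish on some edge have positive codimension among all structures. For them, the bounds of Lemma \ref{lem:pi}(3) and \eqref{eq:strata} improve by $1$, and we may discard them. For the remaining structures, $\End(N)=\C$.

Fix such an $N$, and fix $h$. By Lemma \ref{lem:tangent}, it is enough to prove that $\hom(V_\bullet^{A'},N)=0$ for general $A'\in\cA_h$.

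\emph{Step 3: counting morphisms.} A submodule of $N$ is the direct sum of its restrictions to the maximal intervals in its support. So a nonzero morphism $V_\bullet^{A'}\to N$ yields a surjection $\Xi:V_\bullet^{A'}\to N'$, where $N'\subset N$ is a submodule supported on an interval contained in $[1,p-1]$. There are finitely many such $N'$. Fix one, let $e'$ be its dimension vector, and consider the variety of all pairs $(A',\Xi)$.

The collection of linear maps $\Xi$ is determined by the morphism $\Xi h:Q'_\bullet\to N'$ and by the restrictions $U_k\to N'_k$. Given $\Xi$, the operator $A'$ must satisfy $\Xi A'=\alpha\Xi$ as maps $U_{k-1}\to N'_k$. As $\Xi$ is surjective, these are $e'_ku_{k-1}$ independent affine conditions for each $k$. So the pairs form a variety of dimension at most $\dim\cA_h+\Delta$, where
$$\Delta=\hom(Q'_\bullet,N')+\sum_ke'_k(u_k-u_{k-1}).$$
From the definition of $u_k$,
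\begin{equation}\label{eq:u}
\sum_ke'_k(u_k-u_{k-1})=-\sum_ke'_k(\mu_k+q_k-q_{k-1})-(e,e').
\end{equation}
The exact sequence $0\to Q_\bullet\to Q'_\bullet\to N\to0$ and Lemma \ref{lem:pi}(2) give
$$\hom(Q'_\bullet,N')\le\hom(N,N')+\sum_ke'_k(\sigma_k+q_k-q_{k-1}).$$
With \eqref{eq:dom}, we obtain $\Delta\le\hom(N,N')-(e,e')$. If $N'=N$, the right side is $-1$. Otherwise $\hom(N,N')=0$ because $\End(N)=\C$, and $(e,e')\ge0$ because the two intervals are nested. Hence $\Delta\le0$. Since $\Xi$ can be rescaled, the operators $A'$ which occur form a set of dimension less than $\dim\cA_h$.
\end{proof}

\begin{prop}\label{prop:birational}
The morphism $\pi$ maps $Z$ birationally onto $Y$.
\end{prop}

\begin{proof}
Consider the open subset of $Z$ on which $A'^k$ has rank $v_k$ for all $k$. It is nonempty, and so it is dense by Proposition \ref{prop:normal}. On this subset $A'$ is similar to $A$ and the flag is $(A'^kV)_k$, so $\pi$ is injective there. It remains to see that $\Aut_R(V)\,\iota$ is dense in the space of $R$-linear maps $h\in\Hom^0(Q,V)$. For this, we show that each such $h$ extends to an element of $\End_R(V)$.

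Write the target $V$ as a sum of cyclic modules. The component of $h$ with values in a summand $R/t^k$ kills $Q_k$. So it is defined on the submodule $Q/Q_k$ of $V/A^kV$. It extends to $V/A^kV$ because the ring $R/t^k$ is self-injective.
\end{proof}

\subsection{A vanishing theorem}

Put $W_0=V$ and $W_k=\C^{v_k}$ for $k\ge1$, and let $G=\prod_{k\ge1}GL(W_k)$. Choose splittings $Q_k=L_k\oplus Q_{k+1}$. Let $\M$ be the vector space of all collections of linear maps
$$\alpha:W_k\to W_{k+1},\qquad\beta:W_{k+1}\to W_k,\qquad\gamma_k:L_k\to W_k\qquad(k\ge0).$$
For a point of $\M$, let $h_k:Q_k\to W_k$ be equal to $\beta^{j-k}\gamma_j$ on $L_j$ for $j\ge k$. Put
$$\E=\bigoplus_{k\ge1}\bigl(\End(W_k)\oplus\Hom(L_{k-1},W_k)\bigr).$$
Let $\widehat Z$ be the zero scheme of the $G$-equivariant map $\nu:\M\to\E$ with components $\alpha\beta-\beta\alpha$ and $\alpha\gamma_{k-1}-h_kT|_{L_{k-1}}$. It parametrizes a $\Pi$-module structure on $W$ together with a morphism $(h_k):Q_\bullet\to W$. Define
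$$\hat\pi:\widehat Z\to\End(V)\times\Hom(Q,V),\qquad\hat\pi=(\beta\alpha|_{W_0},\,h_0).$$

Each point of $\M$ has a largest graded subspace $W'\subset W$ which is preserved by $\alpha$ and $\beta$ and has $W'_0=0$. It is the common kernel of all paths ending at $W_0$. We call the point \emph{stable} if $W'=0$, and we write $\M^s$ and $\widehat Z^s$ for the stable loci.

On $\widehat Z$ we have $W'_k=\ker(\beta^k|_{W_k})$, so stability means that the maps $\beta$ are injective. In that case they identify $W$ with a flag in $V$. The $\gamma_k$ then amount to one filtered map $h:Q\to V$. The equations $\alpha\beta=\beta\alpha$ say that the maps $\alpha$ are restrictions of one operator $A'$, and the other equations say that $A'h=hT$. This description holds for points with values in any $\C$-algebra. Hence $\widehat Z^s\to Z$ is a principal $G$-bundle, compatible with $\hat\pi$ and $\pi$.

Both $K/P_V$ and $\Hom^1(V,V)$ have dimension $\sum_{k\ge1}v_k(v_{k-1}-v_k)$. By Proposition \ref{prop:normal},
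$$\dim\widehat Z^s=\sum_{k\ge1}(2v_{k-1}v_k-v_k^2)+\sum_kq_kd_k=\dim\M-\dim\E .$$
So on $\M^s$ the Koszul complex $\cO\otimes\bigwedge^\bullet\E^*$ of $\nu$ is a resolution of $\cO_{\widehat Z^s}$. By adjunction, the canonical bundle $\omega_Z$ is the line bundle associated with the character
\begin{equation}\label{eq:kappa}
\kappa=\det\M^*\otimes\det\E=\bigotimes_{k=1}^{p-1}(\det W_k)^{q_{k-1}-q_k}.
\end{equation}

\begin{lem}\label{lem:window}
Let $U$ be one of the $G$-modules $\bigwedge^j\E^*$ or $\kappa\otimes\bigwedge^j\E^*$. Then restriction gives isomorphisms $H^i(\M,\cO\otimes U)^G\cong H^i(\M^s,\cO\otimes U)^G$ for all $i$.
\end{lem}

\begin{proof}
We follow \cite[Section 2]{Te}. Stratify $\M$ by the dimension vector $e$ of $W'$, which is upper semicontinuous. The strata with $e\ne0$ can be removed one at a time, each being closed in what remains. So it suffices to show that the local cohomology of $\cO\otimes U$ along such a stratum $\Sigma$ has no $G$-invariants.

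Fix $W'$ of dimension vector $e$, with stabilizer $P'\subset G$. Let $\lambda$ be a cocharacter of $G$ with weight $1$ on $W'$ and weight $0$ on a complement. Write $\M=\M_{-1}\oplus\M_0\oplus\M_1$ for the weight decomposition. The points preserving $W'$ form $\M_0\oplus\M_1$, and the maps they induce on $W/W'$ depend only on the component in $\M_0$. Hence
$$\Sigma=G\times_{P'}\Sigma',\qquad\Sigma'=\Sigma_0\times\M_1,$$
with $\Sigma_0$ open in $\M_0$. Put $b=\dim G/P'=\sum e_k(v_k-e_k)$. Then $\Sigma$ is smooth of codimension $c=\dim\M_{-1}-b$, and $\lambda$ has weight $-1$ on its normal bundle $\mathcal N$ over $\Sigma_0$. The maps $\gamma_k$ have weights $0$ and $1$ only, so
$$\dim\M_{-1}=\sum_ke_k(v_{k-1}-e_{k-1}+v_{k+1}-e_{k+1}).$$
This gives $c=b+\sum e_k\mu_k+(e,e)$.

The weights of $\E^*$ are at most $1$, and the weight $1$ has multiplicity $b$. By \eqref{eq:kappa} and \eqref{eq:dom}, every weight of $U$ is at most $b+\sum e_k\mu_k$, which is less than $c$.

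The only nonzero local cohomology sheaf of $\cO\otimes U$ along $\Sigma$ is in degree $c$. It has an exhaustive filtration with quotients
$$\mathcal F=U\otimes\det\mathcal N\otimes\mathrm{Sym}^i\mathcal N,\qquad i\ge0.$$
By the estimate above, $\mathcal F$ has negative weights over $\Sigma_0$. Functions on $\M_1$ have nonpositive weights, so $H^*(\Sigma',\mathcal F)$ has negative weights. The nilradical $\fu$ of $\mathrm{Lie}(P')$ has weight $1$, so $H^*(\fu,H^*(\Sigma',\mathcal F))$ also has negative weights. It therefore has no invariants under the Levi subgroup of $P'$ centralizing $\lambda$. These invariants form the second page of a spectral sequence converging to $H^*(\Sigma,\mathcal F)^G$, which must vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nil}]
By Lemma \ref{lem:window}, the Koszul complex of $\nu$ has the same invariant hypercohomology on $\M$ as on $\M^s$, and so does its twist by $\kappa$. On the affine space $\M$, this hypercohomology is concentrated in nonpositive degrees. On $\M^s$ it is $H^*(Z,\cO_Z)$, respectively $H^*(Z,\omega_Z)$. Hence
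\begin{equation}\label{eq:vanish}
H^i(Z,\cO_Z)=H^i(Z,\omega_Z)=0\ \ (i>0),\qquad\C[\widehat Z]^G\cong H^0(Z,\cO_Z).
\end{equation}

By the first fundamental theorem of invariant theory (cf.\ \cite{LP}), $\C[\M]^G$ is generated by the traces of closed paths and by the entries of paths which start at $W_0$ or at some $L_k$ and end at $W_0$. On $\widehat Z$, put $A'=\beta\alpha|_{W_0}$. The relations $\alpha\beta=\beta\alpha$ turn each path from $W_k$ to $W_0$ into some $A'^j\beta^k$. They turn each closed path at $W_k$, $k\ge1$, into some $(\alpha\beta)^j$, whose trace for $j\ge1$ equals $\tr A'^j$ by cyclicity. So the map
$$\hat\pi^*:\C[\End(V)\times\Hom(Q,V)]\to\C[\widehat Z]^G$$
is surjective. By \eqref{eq:vanish} and Proposition \ref{prop:birational}, its kernel is the ideal of $Y$. Thus
\begin{equation}\label{eq:image}
\C[Y]=H^0(Z,\cO_Z),\qquad\hat\pi(\widehat Z)\subset Y .
\end{equation}

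Since $Z$ is normal, so is $Y$. We also have $R\pi_*\cO_Z=\cO_Y$. By Grothendieck duality, the dualizing complex of $Y$ is a shift of $R\pi_*\omega_Z$. It is concentrated in one degree by \eqref{eq:vanish}. So $Y$ is Cohen--Macaulay, with $\omega_Y=\pi_*\omega_Z$.

Finally, let $x'=(A',B')$ satisfy \eqref{eq:ineq} for $f=t,\dots,t^p$. This means that the subspaces
$$V'_k=A'^kV+\eps_{x'}(\Lambda_{t^k}(x))$$
have dimension at most $v_k$. For $k=p$ we get that $\eps_{x'}$ kills $\Lambda_{t^p}(x)=\ker\eps_x$. So $\eps_{x'}=h\eps_x$ for a map $h:Q\to V$ with $A'h=hT$ and $B'=hB$. Now $V'_\bullet$ is an $A'$-filtration, and $h$ is a morphism $Q_\bullet\to V'_\bullet$. Adding $v_k-\dim V'_k$ copies of $S_k$ to $V'_\bullet$ for each $k\ge1$, we obtain a point of $\widehat Z$ above $(A',h)$. By \eqref{eq:image}, $(A',h)\in Y$, and so $x'\in\Kx$.
\end{proof}

\subsection{An orbit closure without rational singularities}

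We use two known results. The first is Kempf's criterion: a normal Cohen--Macaulay variety $X$ with a resolution $\rho:\widetilde X\to X$ has rational singularities if and only if $\rho_*\omega_{\widetilde X}=\omega_X$ \cite[Lemma 5.12]{KoM}. The second is Musta\c t\u a's theorem that a local complete intersection variety with rational singularities has irreducible jet schemes \cite{Mu}.

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Let $\ell=45$ and $p=2\ell$, and put
$$Q^1=\bigoplus_{k=1}^{p-1}(R/t^k)^{\ell},\qquad Q^2=\bigoplus_{k=1}^{p-1}(t^kR/t^pR)^{\ell},\qquad V=Q^1\oplus(R/t^p)^{\ell(p-1)}.$$
Let $A$ be multiplication by $t$ on $V$, let the columns of $B$ generate $Q^1\oplus Q^2\subset V$, and let $C=0$ and $D=0$. Here $q_k=\ell(p-1)$ for $0\le k<p$, so $\omega_Z$ is trivial by \eqref{eq:kappa}. Hence $\omega_Y=\pi_*\omega_Z$ is trivial and $Y$ is Gorenstein. If $Y$ had rational singularities, then a generator of $\omega_Z$ would be regular on a resolution of $Z$. So $Z$ and $Z_0$ would have rational singularities too.

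On a summand $t^kR/t^pR$ of $Q^2$, the map $h$ is given by an arbitrary vector of $V_k$. So $Z_0$ is the product of an affine space with the variety $Z_0$ attached to $Q^1\subset V$. From now on we take $Q=Q^1$, so that $\mu_k=q_{k-1}-q_k=\ell$ for $1\le k<p$. We claim that
\begin{equation}\label{eq:claim}
\dim\{(z,\Xi):\ z\in Z_0,\ \Xi:V_\bullet^{A'}\to N(z)\text{ a nonzero morphism}\}\ge\delta .
\end{equation}
By Lemma \ref{lem:tangent}, this implies that the part of the first jet scheme of $Z_0$ over the singular locus has dimension at least $2\delta$. The jet scheme is then reducible, which proves the theorem.

Let $e_k=\min(k,p-k)$ for $0\le k\le p$, so that $(e,e)=90$. Let $\mathcal C$ be the variety of pairs $(N,g)$ with $N$ a $\Pi$-module structure on $(\C^{e_k})$ and $g\in\Aut(N)$. Let $\fu\subset\fgl(\ell,\C)$ be the standard parabolic nilradical with three blocks of size $15$, and let $F_k\subset\C^\ell$ be the member of the standard flag of codimension $k$. Each $\xi\in\fu$ defines a module with
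$$N_k=\C^\ell/F_k,\qquad N_{\ell+k}=F_k\qquad(0\le k\le\ell),$$
where $\alpha$ is induced by $\xi$ and $\beta$ by the identity. Each $\xi'\in\fu$ commuting with $\xi$ gives an automorphism $1+\xi'$. Since $\dim\fu=3\cdot15^2$ and $\dim[\fu,\fu]=15^2$, the commuting pairs form a variety of dimension at least $5\cdot15^2$. An element of $GL(e)$ carrying one of these modules to another commutes with $\beta$, so it is induced by an upper triangular matrix. Therefore
$$\dim\mathcal C-\dim GL(e)\ \ge\ 5\cdot15^2-\tfrac12\cdot45\cdot46=90 .$$

We have $Q/Q_j=\bigoplus_k(R/t^{\min(j,k)})^\ell$. Given a module $N$ of dimension vector $e$ and linear maps $\phi_k:N_k\to\C^\ell$, the formula
$$N_j\ni w\ \mapsto\ \Bigl(\sum_{0\le i<\min(j,k)}\phi_k(\alpha^{k-1-i}\beta^{j-1-i}w)\,t^i\Bigr)_k$$
defines a morphism $N\to Q/Q_\bullet$. Indeed, compatibility with $\beta$ is clear, and compatibility with $\alpha$ follows from the relations and from $N_0=0$. Taking $j=k$ and $i=k-1$, we see that the morphism determines the $\phi_k$ and is injective when they are. Since $e_k\le\ell$, general $\phi_k$ are injective. So the pairs consisting of a submodule $N=Q'_\bullet/Q_\bullet$ of dimension vector $e$ and an automorphism $g$ of $N$ form a variety of dimension at least $90+\sum e_k\mu_k$.

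Fix such a pair. We have $Q'_p=0$ and $q'_k\le q_k+1\le d_k$ for $k<p$, so $Z_N$ is nonempty. Fix $h$ and the subspaces $U_k$ as in the proof of Proposition \ref{prop:normal}. Let $\Xi h$ be the projection $Q'_\bullet\to N$ followed by $g$, and choose the restrictions $U_k\to N_k$ arbitrarily. This determines surjective maps $\Xi:V_k\to N_k$ commuting with $\beta$. By the relations in $N$, they form a morphism $V_\bullet^{A'}\to N$ as soon as $\Xi A'=\alpha\Xi$ as maps $U_{k-1}\to N_k$ for all $k$. By \eqref{eq:u}, the resulting pairs $(A',\Xi)$ form a variety of dimension $\dim\cA_h-(e,e)$. Letting $h$ vary and using \eqref{eq:ZN}, we get a family of pairs $(z,\Xi)$ of dimension $\delta-\sum e_k\mu_k-90$. Since $(z,\Xi)$ determines $(N,g)$, the claim \eqref{eq:claim} follows.
\end{proof}

\begin{rem}
In this example $n-m$ is large. We do not decide whether all orbit closures have rational singularities when $m=n-1$.
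\end{rem}

\section{Standard forms and the varieties $\fg(l)$}

We now determine the range of the invariants in Theorem \ref{thm:A}(1), and then specialize to $m=n-1$.

\subsection{The set of orbits}

\begin{dfn}\label{dfn:data}
An \emph{orbit datum} consists of submodules $\Lambda_{a,k}\subset R^{r+s}$ for $a\in\C$, $k\ge0$, and integers $\mu_{a,k}$ for $a\in\C$, $k\ge1$, almost all zero, such that the following conditions hold.
\begin{enumerate}
\item $\Lambda_{a,0}=R^{r+s}$, and $\Lambda_\infty:=\bigcap_{a,k}\Lambda_{a,k}$ spans over $\C(t)$ the graph of an $s\times r$ matrix $F$ of rational functions regular at $\infty$.
\item $(t-a)\Lambda_{a,k}+\Lambda_\infty\subset\Lambda_{a,k+1}\subset\Lambda_{a,k}$, and the first inclusion is an equality for all but finitely many pairs $(a,k)$.
\item $\mu_{a,k}\ge\sigma_{a,k}:=\dim\ker\bigl(t-a:\Lambda_{a,k-1}/\Lambda_{a,k}\to\Lambda_{a,k}/\Lambda_{a,k+1}\bigr)$.
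\end{enumerate}
We put $q_{a,k}=\dim\Lambda_{a,k}/\Lambda_{a,k+1}$ and $d_{a,k}=s+\sum_{j>k}\mu_{a,j}$.
\end{dfn}

To $x\in X_{m,r,s}$ we attach the modules $\Lambda_{a,k}=\Lambda_{(t-a)^k}(x)$ and the multiplicities $\mu_{a,k}$ of $R/(t-a)^k$ as a direct summand of $E(x)$.

\begin{thm}\label{thm:data}
This assignment is a bijection from $\bigsqcup_{m\ge0}X_{m,r,s}/GL(m,\C)$ onto the set of orbit data. If $\mathrm{pr}:R^{r+s}\to R^r$ is the projection, then
\begin{align*}
m&=\dim R^r/\mathrm{pr}(\Lambda_\infty)+\sum_{a}\sum_{k\ge1}k\,(\mu_{a,k}+q_{a,k}-q_{a,k-1}),\\
\dim K\cdot x&=m^2-\sum_a\sum_{k\ge0}(d_{a,k}-s)(d_{a,k}-q_{a,k}).
\end{align*}
\end{thm}

\begin{proof}
Put $E=E(x)$ and $Q=\eps_x(R^{r+s})$. By \eqref{eq:E}, the map
\begin{equation}\label{eq:rat}
E\to\C(t)^s,\qquad(z,y)\mapsto C(t-A)^{-1}z+y
\end{equation}
is $R$-linear, and its kernel is the torsion submodule. It sends $\eps_x(u,y)$ to $F_xu-y$. As $\Lambda_\infty=\ker\eps_x$, condition (1) holds with $F=F_x$. The quotient $E/Q$ is finite dimensional. So for all but finitely many $(a,k)$, we have $(t-a)^kE\subset Q$ after localization at $a$. This gives (2). Condition (3) is proved like \eqref{eq:dom}.

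The datum determines $E$ up to isomorphism. By \eqref{eq:corner} it determines $m$ and the similarity class of $A$. So the assignment is injective by Theorem \ref{thm:A}(1).

We now construct a representative from a datum. Let $Q=R^{r+s}/\Lambda_\infty$ and $Q_{a,k}=\Lambda_{a,k}/\Lambda_\infty$. By (2), the graded $\C[t-a]$-module $\bigoplus_kQ_{a,k}/Q_{a,k+1}$ is finitely generated, and for almost all $a$ it is generated in degree $0$. Write it as a direct sum of cyclic graded modules. For each generator of degree $j>0$, choose a lift $w\in Q_{a,j}$ and adjoin to $Q$ an element $z_w$ with $(t-a)^jz_w=w$. Do this for every $a$, and then add $\mu_{a,k}-\sigma_{a,k}$ direct summands $R/(t-a)^k$. Call the result $E$, and let $\eps:R^{r+s}\to Q\subset E$ be the natural map.

Let $E^a$ be generated by $Q$ and the elements $z_w$ adjoined for one value $a$. Filter it by
$$E^a_k=Q_{a,k}\oplus\mathrm{span}\{(t-a)^iz_w:\ k\le i<\deg w\},$$
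where $\deg w$ is the degree of the generator lifted by $w$. The associated graded module is obtained from that of $Q$ by prolonging each cyclic summand down to degree $0$. So $E^a_{k+1}=(t-a)E^a_k+E^a_{k+2}$. For large $k$ we have $E^a_{k+1}=(t-a)E^a_k$ by (2), and by descending induction this holds for all $k$. Hence $Q\cap(t-a)^kE^a=Q_{a,k}$, and $R/(t-a)^k$ occurs $\sigma_{a,k}$ times as a summand of $E^a$. The elements adjoined at other points do not change the localization at $a$. Therefore $\eps^{-1}((t-a)^kE)=\Lambda_{a,k}$, and $E$ has the multiplicities $\mu_{a,k}$.

The map $\eps(u,y)\mapsto Fu-y$ extends uniquely to an $R$-linear map $E\to\C(t)^s$. Let $V\subset E$ be the preimage of the vectors vanishing at $\infty$. Embedding $R^s$ by $y\mapsto-\eps(0,y)$, we have $E=V\oplus R^s$, and $V$ is finite dimensional. For $z\in V$ and $u\in\C^r$, write
\begin{equation}\label{eq:standard}
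tz=(Az,Cz),\qquad\eps(u,0)=(Bu,Du).
\end{equation}
The vectors $Cz$ and $Du=F(\infty)u$ are constant. So \eqref{eq:standard} defines a matrix $x$ with $(E(x),\eps_x)\cong(E,\eps)$, and $x$ has the given datum.

We have $m=\dim Q/R^s+\dim E/Q$. The first term is $\dim R^r/\mathrm{pr}(\Lambda_\infty)$. There are $\sigma_{a,k}+q_{a,k}-q_{a,k-1}$ generators of degree $k\ge1$ at $a$, and this gives the formula for $m$.

Finally, \eqref{eq:rat} shows that the subspace $\C^m\subset E(x)$ is determined by the pair $(E(x),\eps_x)$. So the stabilizer of $x$ in $K$ is the group of automorphisms of $E$ fixing $Q$ pointwise. It is open in $1+\Hom_R(E/Q,E)$, and its dimension is
$$\sum_{a,k}\mu_{a,k}\dim E/(Q+(t-a)^kE)=\sum_{a,k}\mu_{a,k}\sum_{j<k}(d_{a,j}-q_{a,j}).$$
Changing the order of summation gives the second formula.
\end{proof}

\subsection{Eigenvalue coincidences}

Let $m=n-1$, so that $r=s=1$. As scalars act trivially, the $K$-orbits coincide with the orbits of the group $GL(n-1,\C)\times GL(1,\C)$ used in \cite{CE}. Put $O=\C[[\tau]]$ and $L=O\oplus0\subset O^2$.

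\begin{dfn}\label{dfn:walk}
A \emph{walk} is a chain of $O$-submodules $O^2=\Lambda_0\supset\Lambda_1\supset\cdots$ with $\tau\Lambda_k\subset\Lambda_{k+1}$, such that the sets
$$I=\{k:\Lambda_{k+1}\cap L\ne\Lambda_k\cap L\},\qquad J=\{k:\Lambda_{k+1}+L=\Lambda_k+L\}$$
are finite. Let $\sigma_k$ be the dimension of the kernel of $\tau:\Lambda_{k-1}/\Lambda_k\to\Lambda_k/\Lambda_{k+1}$. We define $\cW(l)$ to be the set of walks together with integers $\mu_k\ge\sigma_k$, $k\ge1$, such that
$$|J|+\sum_kk\mu_k=l .$$
\end{dfn}

The $k$-th step of a walk is the choice of a subspace of the plane $\Lambda_k/\tau\Lambda_k$. This plane has a distinguished line, the image of $\Lambda_k\cap L$. The subspace is zero if $k\in I\setminus J$, the whole plane if $k\in J\setminus I$, the distinguished line if $k\notin I\cup J$, and any other line if $k\in I\cap J$. So the walks with given $I$ and $J$ form an affine space of dimension $|I\cap J|$, on which the conditions $\sigma_k\le\mu_k$ are open.

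\begin{proof}[Proof of Corollary \ref{cor:C}]
Since $\det(t-x)=(t-F_x)\chi_A$, fixing the two characteristic polynomials is the same as fixing $\chi_A$ and $F=F_x$. If $n_a\ge0$ is the order of the pole of $F$ at $a$, then
\begin{equation}\label{eq:la}
l_a=\ord_a\chi_A-n_a .
\end{equation}
Choose a basis of $R^2$ whose first vector spans the graph of $F$ over $\C(t)$, and complete at $a$ with $\tau=t-a$. Conditions (1) and (2) of Definition \ref{dfn:data} then say that each chain $(\Lambda_{a,k})_k$ is a walk, and that its sets $I_a,J_a$ are empty for almost all $a$. The module $\Lambda_\infty$ is generated by $\prod_a(t-a)^{|I_a|}$ times the first basis vector.

Let $E\supset Q$ be the modules attached to such a datum, completed at $a$, and let $\bar E\supset\bar Q$ be their images under \eqref{eq:rat}. Then $\bar Q=O+OF$, so $\bar Q/O$ has length $n_a$. For large $k$ we have $Q_{a,k}=\tau^kE$. Taking images gives $\tau^{k-|J_a|}\bar Q=\tau^k\bar E$, so $\bar E/\bar Q$ has length $|J_a|$. The torsion of $E$ has length $\sum_kk\mu_{a,k}$. Hence
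$$\ord_a\chi_A=\dim E/O=\sum_kk\mu_{a,k}+|J_a|+n_a .$$
Comparing with \eqref{eq:la} and applying Theorem \ref{thm:data}, we get the bijection with $\prod_a\cW(l_a)$.

It remains to find the dimension of $\cW(l)$. Take $l_a=l$. The module $E/Q$ and the torsion of $E$ both have length at most $l$. So for $k\ge l$ the module $Q_{a,k}$ equals $\tau^kE$ and is torsion free, and hence $I,J\subset[0,l-1]$. Thus $\cW(l)$ is a finite union of open subsets of affine spaces of dimensions $|I\cap J|$. The torsion of $Q$ has length $|I|$ and embeds in that of $E$. So $|I|+|J|\le l$, and $|I\cap J|\le c:=\lfloor l/2\rfloor$.

For $c\ge1$, take $I=J=\{0,\dots,c-1\}$. Each $\Lambda_k/\Lambda_{k+1}$ is then a line, and $\sigma_k\ne0$ only if $\Lambda_{k+1}=\tau\Lambda_{k-1}$, which forces $k=c$. So we may take $\mu_c=1$ and all other $\mu_k=0$, and then increase $\mu_1$ by $1$ if $l$ is odd. This gives a family of dimension $c$.
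\end{proof}

\begin{rem}
The set $\cW(0)$ is a point and $\cW(1)$ has three elements. The first modulus appears in $\cW(2)$. The matrices
$$x_c=\begin{pmatrix}0&1&1\\0&0&0\\0&c&0\end{pmatrix},\qquad c\in\C^\times,$$
are regular nilpotent and have regular nilpotent $2\times2$ corners. No two of them are $K$-conjugate, since $\Lambda_t(x_c)=\{(u,y):y(0)=-c\,u(0)\}$.
\end{rem}

\begin{rem}
Theorem \ref{thm:A}(1) also gives complete invariants for the action of $O(m,\C)$ on $\mathfrak{so}(n,\C)$, by the usual square root argument. Suppose that $x$ and $gxg^{-1}$ are skew-symmetric, with $g\in K$. Then $g^{\mathsf T}g$ commutes with $x$. It has a square root $g_0\in K$ which is a polynomial in $g^{\mathsf T}g$. The element $gg_0^{-1}$ lies in $O(m,\C)$ and conjugates $x$ to $gxg^{-1}$.
\end{rem}

\end{document}
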